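\documentclass[leqno]{amsart}
\usepackage{amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{exm}[thm]{Example}
\newtheorem{rec}[thm]{Recollection}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\bG}{\overline{\Gamma}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\Kp}{K_0^{(p)}}
\newcommand{\mm}{/\!\!/}
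\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\BAR}{Bar}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator*{\colim}{colim}

\title[Spectral Green functors and Galois descent]{Spectral Green functors and the failure of Galois descent in algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly how far rational algebraic $K$-theory is from satisfying Galois descent for $E_\infty$ rings. Descent can fail, both rationally and $K(1)$-locally, for a faithful quadratic Galois extension. What survives is an induction theorem: the $K$-theory Green functor of any faithful finite Galois extension is rationally induced from the abelian subgroups of prime power order, and no smaller family will do. For $\ZZ$-algebras the optimal family consists of the cyclic subgroups of prime power order. We also prove that descent does hold, after every periodic localization, when the order of the group is invertible and when the rings are algebras over a field.
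\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Summary}

This paper concerns the Green functor that algebraic $K$-theory attaches to a Galois extension, and the subgroups on which that Green functor depends.

Start with a Galois extension $A\to B$ of ordinary commutative rings, with finite group $G$. The $A$-module $B$ is locally free of rank $|G|$, so its class is invertible in $K_0(A)_\QQ$. By the projection formula the transfer is rationally surjective, and it follows that
\[K_*(A)_\QQ\cong\bigl(K_*(B)_\QQ\bigr)^G.\]
Thomason \cite{Tho85} proved the much deeper fact that, under mild hypotheses, Galois descent also holds after $K(1)$-localization.

Rognes \cite{Rog} extended Galois theory to $E_\infty$ rings. Here $B$ is a perfect $A$-module, but it need not be locally free, as $KO\to KU$ shows. Clausen, Mathew, Naumann and Noel \cite{CMNN1} found that the elementary step is the only one at issue: \emph{if} the transfer $K_0(B)_\QQ\to K_0(A)_\QQ$ is surjective, then descent holds after every periodic localization. They verified this hypothesis in many examples. To our knowledge it has remained open whether it holds for every faithful Galois extension.

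It does not. Consider the faithful $C_2$-Galois extension of cochain algebras
\[A=C^*(\mathbf{RP}^2;\ZZ/2^{12})\longrightarrow B=C^*(S^2;\ZZ/2^{12}).\]
In Ex.~\ref{exm:rp2} we construct a homomorphism $K_0(A)\to\ZZ$ that sends $[A]$ to $2$ and $[B]$ to $3$. So $[B]-2[A]$ has infinite order, although it dies in $K_0(B)$. Rational descent fails for this extension, and so does $K(1)$-local descent at every odd prime.

To measure the failure we use the spectral Green functor $G/H\mapsto K(B^{hH})$ of Barwick, Glasman and Shah \cite{BGS}. The rational Burnside ring of $G$ has one primitive idempotent $e_H$ for each conjugacy class of subgroups, and it maps to $K_0(A)_\QQ$. Call $H$ \emph{essential} if the image of $e_H$ is nonzero. Rational descent says that no nontrivial subgroup is essential. Our main result says which subgroups can be.

\begin{mainthm}\label{thm:A}
Let $H$ be a subgroup of a finite group $G$.
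\begin{enumerate}
\item There is a faithful $G$-Galois extension of $E_\infty$ rings for which $H$ is essential if and only if $H$ is abelian of prime power order.
\item There is such an extension of $E_\infty$ $\ZZ$-algebras if and only if $H$ is cyclic of prime power order.
\end{enumerate}
\end{mainthm}

Thus for every faithful $G$-Galois extension we have
\[K_*(A)_\QQ\cong\lim_{G/H}K_*(B^{hH})_\QQ,\]
where $G/H$ runs over the orbits whose isotropy is abelian of prime power order, and this is false for every smaller family. The obstruction to descent is a wild phenomenon, and it occurs only in mixed characteristic:

\begin{mainthm}\label{thm:B}
Let $A\to B$ be a faithful $G$-Galois extension. Assume that $|G|$ is invertible in $\pi_0A$, or that $A$ is an $E_\infty$ algebra over a field. Then $[B]=|G|$ in $K_0(A)_\QQ$. Consequently
\[L_{T(n)}K(A)\simeq(L_{T(n)}K(B))^{hG}\]
for every $n\geq0$ and every prime, and likewise for $L_{K(n)}$, $L_n^f$ and $L_n$.
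\end{mainthm}

The main input for Th.~\ref{thm:B} is a general fact about invertible modules. A \emph{strict line} over $A$ is a symmetric monoidal functor from the discrete group $\ZZ$ to $\Mod_A$. We write it $w\mapsto L^w$.

\begin{mainthm}\label{thm:C}
For every strict line $L$ over an $E_\infty$ ring $A$, there is an integer $n\geq1$, none of whose prime factors is invertible in $\pi_0A$, such that $[L]^n-1$ is nilpotent in $K_0(A)$.
\end{mainthm}

For ordinary rings one proves this, with $n=1$, by trivializing $L$ Zariski locally. We cannot do that. Instead we attach $E_\infty$ cells to kill all maps $\Sigma^iL\to A$, which eventually kills $A$, and we show that each attachment loses only those classes on which $[L]$ is quasi-unipotent. This occupies \S\S\ref{sec:rees}--\ref{sec:rational}. The examples are in \S\ref{sec:examples}, and the three theorems are proved in \S\ref{sec:induction}.

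\subsection*{Warning}
Our extensions are Galois in the $\infty$-category of all spectra. The descent conjecture of Ausoni and Rognes \cite{AR} concerns $K(n)$-local extensions and only the localization at $T(n+1)$. Our examples do not contradict it; see \S\ref{sec:epilogue}.

\section{The Green functor of a Galois extension}

\begin{rec}
Let a finite group $G$ act on an $E_\infty$ $A$-algebra $B$. The extension is \emph{$G$-Galois} if the canonical maps $A\to B^{hG}$ and $B\otimes_AB\to\prod_GB$ are equivalences. It is \emph{faithful} if $B\otimes_A-$ is conservative. Faithful Galois extensions are stable under base change. For $H\leq G$ the extension $B^{hH}\to B$ is faithful and $H$-Galois, and for $H$ normal $A\to B^{hH}$ is faithful and $G/H$-Galois \cite[Ch.~7]{Rog}. Moreover $\Perf(A)\simeq\Perf(B)^{hG}$ \cite{MatGal}.
\end{rec}

\begin{cnstr}
Apply the $K$-theory of group actions \cite[\S8]{BGS} to $\Perf(B)$. The result is a spectral Green functor with value $K(B^{hH})$ at $G/H$. Its unit gives a homomorphism from the Burnside ring,
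\[\Omega(G)\to K_0(A),\qquad T\mapsto[B_T],\quad\text{where } B_T=\Bigl(\prod_TB\Bigr)^{hG}.\]
If $A$ is an $E_\infty$ algebra over $R$, this factors through $K_0(\Fun(BG,\Perf(R)))$, by way of the symmetric monoidal functor $V\mapsto(V\otimes_RB)^{hG}$.
\end{cnstr}

\begin{dfn}
Let $e_H=e^G_H\in\Omega(G)_\QQ$ be the idempotent whose number of $H'$-fixed points is $1$ if $H'$ is conjugate to $H$ and $0$ otherwise. We say that $H$ is \textbf{\emph{essential}} if $e_H$ is nonzero in $K_0(A)_\QQ$.
\end{dfn}

\begin{lem}\label{lem:essential}
Let $A\to B$ be a faithful $G$-Galois extension.
\begin{enumerate}
\item $H$ is essential for $A\to B$ if and only if it is essential for $B^{hH}\to B$.
\item The transfers from a family $\cF$ of subgroups span $K_0(A)_\QQ$ if and only if $\cF$ contains every essential subgroup.
\end{enumerate}
\end{lem}
\begin{proof}
The element $e_H^G$ restricts to $e_H^H$, and the transfer of $e_H^H$ is $[N_GH:H]\,e_H^G$. This gives (1). Since the $e_H$ sum to $1$, it also gives the ``if'' in (2). For $H\notin\cF$, the restriction of $e_H$ to each member of $\cF$ vanishes, so $e_H$ annihilates all transfers from $\cF$. This gives the converse.
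\end{proof}

When (2) holds, Dress's theorem \cite{Dress} identifies $K_*(A)_\QQ$ with the limit of the $K_*(B^{hH})_\QQ$ over the orbits with isotropy in $\cF$. When it fails, some $e_H$ is a nonzero element of the kernel of the map to this limit. For the trivial family, the condition is that $e_1=[B]/|G|$ be equal to $1$.

We shall use the following two results.

\begin{thm}[{\cite[\S1]{CMNN1}}]\label{thm:cmnn}
If $A\to B$ is $G$-Galois and the transfer $K_0(B)_\QQ\to K_0(A)_\QQ$ is surjective, then $\mathrm{L}K(A)\simeq(\mathrm{L}K(B))^{hG}$ whenever $\mathrm L$ is one of $L_{T(n)}$, $L_{K(n)}$, $L_n^f$, $L_n$, for any $n\geq0$ and any prime.
\end{thm}

\begin{thm}[{\cite{Swan}, \cite[Th.~E]{CMNN2}}]\label{thm:swan}
The ring $K_0(\Fun(BG,\Perf(R)))_\QQ$ is spanned by transfers from cyclic subgroups if $R=\ZZ$, and by transfers from abelian subgroups if $R=MU$.
\end{thm}

Hence essential subgroups are cyclic for $\ZZ$-algebras and abelian for $MU$-algebras.

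\section{Galois extensions with essential subgroups}\label{sec:examples}

A finite, cohomologically trivial $C_2$-module need not have twice the length of its invariants. An example is $\ZZ[C_2]/(3+g)$, where $g$ is the generator. In this section we turn this classical fact into a statement about Galois extensions.

\begin{ntn}
Let $\Sph[\tau]=\Sigma^\infty_+\mathbf N$. The quotients $\Sph[\tau]/\tau^k$ are $E_\infty$ $\Sph[\tau]$-algebras, being suspension spectra of pointed commutative monoids. We write $N/\tau^k$ for the base change of an object $N$.
\end{ntn}

\begin{lem}\label{lem:telescope}
Let $N$ be an object of a presentable stable $\Sph[\tau]$-linear $\infty$-category, and assume that $\tau^j$ is null on $N$. Then $N/\tau^j$ has an $\Sph[\tau]/\tau^{2j}$-linear endomorphism whose mapping telescope has underlying object $N$. In particular, $N$ admits an $\Sph[\tau]/\tau^{2j}$-module structure.
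\end{lem}
\begin{proof}
Let $i\colon N\to N/\tau^j$ and $\partial\colon N/\tau^j\to\Sigma N$ be the canonical maps. By assumption $\partial$ has a section. Extend it to an $\Sph[\tau]/\tau^j$-linear map $h\colon\Sigma N/\tau^j\to N/\tau^j$. Let $\beta\colon N/\tau^j\to\Sigma N/\tau^j$ be the boundary map of
\[N/\tau^j\to N/\tau^{2j}\to N/\tau^j.\]
It is $\Sph[\tau]/\tau^{2j}$-linear, and its underlying map is $\Sigma i\circ\partial$. The endomorphism $\Sigma^{-1}(\beta h)$ therefore has underlying map $ir$, where $r=\Sigma^{-1}(\partial h)$. Since $ri\simeq\mathrm{id}$, its telescope is $N$.
\end{proof}

The same proof applies to graded objects, with $\tau$ of weight $1$. The resulting endomorphism preserves weights.

\begin{dfn}\label{dfn:valued}
Fix a prime $p$. A \textbf{\emph{valued pair}} consists of an $E_\infty$ $\Sph[\tau]$-algebra $\Lambda$ and an $E_1$ $\Lambda$-algebra $D$ with the following properties.
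\begin{enumerate}
\item $\Lambda/\tau$ admits the structure of an $E_\infty$ $\FF_p$-algebra.
\item $\cO=\pi_0D$ is a principal ideal domain in which $\tau$ is a prime element, and $\pi_*D$ is either $\cO$ or $\cO[v^{\pm1}]$, with $v$ of positive even degree.
\end{enumerate}
For a $D$-module $Z$ we put
\[\rk Z=\sum_i(-1)^i\operatorname{rank}_\cO\pi_iZ,\qquad\len Z=\sum_i(-1)^i\operatorname{length}_\cO\pi_iZ\]
when these are finite. Here $i$ runs over $\ZZ$ in the first case and over $\ZZ/|v|$ in the second. Both functions are additive in cofiber sequences.
\end{dfn}

\begin{exm}\label{exm:Z}
Take $\Lambda=D=\ZZ$ and $\tau=p$. We call this the pair of height $0$.
\end{exm}

\begin{exm}\label{exm:adams}
For a spectrum $Y$ put $\Fil^iY=\Tot\,\tau_{\geq i}(Y\otimes\FF_p^{\otimes\bullet+1})$, as is done for $MU$ in \cite{GIKR}. This is a lax symmetric monoidal functor to complete filtered spectra, and the homotopy of its associated graded is the Adams $E_2$-term of $Y$. So $\Lambda=\bigoplus_{i\in\ZZ}\Fil^i\Sph$ is an $E_\infty$ $\Sph[\tau]$-algebra, with $\tau$ acting by the transition maps. The summand $i=0$ of $\Lambda/\tau$ is $\FF_p$, which gives (1).

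Let $n\geq1$, and choose an $E_1$ structure on connective Morava $K$-theory $k(n)$. Its Adams $E_2$-term is polynomial on a class detecting $v_n$. Hence the $\Fil^ik(n)$ are connective covers of $k(n)$, and the $\Lambda$-algebra $\bigoplus_i\Fil^ik(n)$ has homotopy $\FF_p[\tau,v]$, where $v$ lifts $v_n$. Invert $v$ to obtain $D$. We call this the pair of height $n$. There is an $E_1$ map $K(n)\to D[\tau^{-1}]$.
\end{exm}

The next lemma is a variant of Rognes's cochain examples \cite[\S5.6]{Rog}.

\begin{lem}\label{lem:cochains}
Let $(\Lambda,D)$ be a valued pair, let $G$ be a finite $p$-group, and let $\widetilde X\to X$ be a principal $G$-bundle over a finite complex. For each $k\geq1$,
\[A=(\Lambda/\tau^k)^X\longrightarrow B=(\Lambda/\tau^k)^{\widetilde X}\]
is a faithful $G$-Galois extension.
\end{lem}
\begin{proof}
The unit of $\Fun(X,\Mod_{\Lambda/\tau^k})$ is compact. So $\Mod_A$ embeds, symmetric monoidally, as the localizing subcategory generated by the unit. This subcategory contains all constant local systems. The local system $\prod_G\Lambda/\tau^k$ defined by $\widetilde X$ is a finite extension of copies of $\Lambda/\tau\otimes_{\FF_p}\FF_p[G]$. Since $G$ is a $p$-group, the latter is a finite extension of constant local systems. Thus $\prod_G\Lambda/\tau^k$ lies in $\Mod_A$, where it corresponds to $B$. Now faithfulness and the equivalence $B\otimes_AB\simeq\prod_GB$ can be checked at each point of $X$, where they are clear. Finally $B^{hG}\simeq A$.
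\end{proof}

Under this embedding, $B_T$ corresponds to the local system $\Lambda/\tau^k\otimes T_+$.

\begin{prp}\label{prp:psi}
In this situation, let $N$ be a compact object of $\Fun(X,\Mod_D)$ on which $\tau^j$ is null, and take $k=2j$. There is an exact functor $\Psi$ from $\Perf(A)$ to perfect $\tau$-power torsion $D$-modules such that
\[\Psi(B_T)\simeq\colim_X(N\otimes T_+)\]
for every finite $G$-set $T$.
\end{prp}
\begin{proof}
By Lm.~\ref{lem:telescope}, $N$ admits the structure of a $\Lambda/\tau^k$-module in the $\Lambda$-linear $\infty$-category $\Fun(X,\Mod_D)$. Put $\Psi(V)=\colim_X(N\otimes_{\Lambda/\tau^k}V)$. The formula is immediate. The $D$-module $\Psi(A)=\colim_XN$ is perfect and torsion, and $A$ generates $\Perf(A)$ as a thick subcategory.
\end{proof}

\begin{exm}\label{exm:rp2}
Take the pair of height $0$ at $p=2$, with $G=C_2$ and the covering $S^2\to\mathbf{RP}^2$. Let $F$ be the left Kan extension of $\ZZ$ from a point of $\mathbf{RP}^2$, so that $\pi_0\End(F)=\ZZ[C_2]$. Let $N$ be the cofiber of $3+g\colon F\to F$. Since $(3+g)(3-g)=8$, both maps in $F\to N\to\Sigma F$ are killed by $8$. So $2^6$ is null on $N$, and Pr.~\ref{prp:psi} applies with $k=12$. We get
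\[\Psi(A)=\ZZ/4,\qquad\Psi(B)=\ZZ[C_2]/(3+g)\cong\ZZ/8.\]
The homomorphism $\len\Psi\colon K_0(A)\to\ZZ$ thus sends $[A]$ to $2$ and $[B]$ to $3$.
\end{exm}

\begin{thm}\label{thm:examples}
For every nontrivial finite abelian $p$-group $G$, there is a faithful $G$-Galois extension $A\to B$ for which $\Omega(G)\to K_0(A)$ is injective. If $G$ is cyclic, $A$ may be taken to be a $\ZZ/p^k$-algebra for some $k$.
\end{thm}
\begin{proof}
Let $G$ be generated by $n+1$ elements, with $n=0$ if $G$ is cyclic, and use the pair of height $n$. Let $W=D[\tau^{-1}]$, with trivial $G$-action.

We claim that $W$ is an equivariant retract of $F[\tau^{-1}]$, where $F=D\otimes Y_+$ and $Y$ is a finite free $G$-complex. For $n=0$ take $Y=G$. For $n\geq1$ it suffices to prove the analogous statement for $K(n)$. The vanishing of $K(n)^{tG}$ \cite{GS} says that $K(n)^{hG}\simeq\colim_Y(K(n)\otimes Y_+)^{hG}$, where $Y$ runs over the finite skeleta of $EG$. So the identity of $K(n)$ factors through some $K(n)\otimes Y_+$, as required.

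Let $\epsilon$ be the resulting idempotent of $F[\tau^{-1}]$. As $F$ is compact, for large $m$ the automorphism $\tau^m(\tau\epsilon+1-\epsilon)$ lifts to an equivariant map $f\colon F\to F$. Its cofiber $N$ is compact, and $N[\tau^{-1}]=0$, so some $\tau^j$ is null on $N$. The compact objects of $\Fun(BG,\Mod_D)$ form the filtered colimit, along left Kan extensions, of the compact objects of $\Fun(X,\Mod_D)$ for the finite skeleta $X$ of $BG$. Hence $N$ and the nullhomotopy descend to some $X$. Pr.~\ref{prp:psi} and the projection formula give a faithful $G$-Galois extension and a homomorphism $r=\len\Psi\colon K_0(A)\to\ZZ$ with
\[r(B_T)=\len\,(N\otimes T_+)_{hG}.\]

Consider an endomorphism of a finitely generated $\cO$-module that becomes invertible when $\tau$ is inverted. The length of its cokernel minus the length of its kernel is the $\tau$-adic valuation of its determinant over the fraction field. Applying this to the action of $f$ on $\pi_*(F\otimes T_+)_{hG}$, we find
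\[r(B_T)=m\,\chi(Y/G)\,|T|+\rk\,(W\otimes T_+)_{hG}.\]
For $T=G/H$ the last term is $|H|^n$: this is clear for $n=0$, and for $n\geq1$ the module $K(n)_*BH$ is even of rank $|H|^n$ \cite{HKR}. Since $G$ is abelian, it follows that for all $T$
\[\rk\,(W\otimes T_+)_{hG}=\frac1{|G|}\sum_{g_0,\dots,g_n\in G}\bigl|T^{\langle g_0,\dots,g_n\rangle}\bigr|.\]
So for $H\neq1$, the number $|G|\,r(e_H)$ counts the $(n+1)$-tuples that generate $H$, and it is positive. Also $r(e_1)\in1/|G|+\ZZ$ is nonzero. Thus every $e_H$ is nonzero in $K_0(A)_\QQ$.
\end{proof}

\begin{cor}\label{cor:K1}
For every prime $p$ there is a faithful $C_p$-Galois extension for which
\[K(A)_\QQ\to(K(B)_\QQ)^{hC_p}\quad\text{and}\quad L_{K(1)}K(A)\to(L_{K(1)}K(B))^{hC_p}\]
are not injective on $\pi_0$. Here $K(1)$ is taken at any prime $\ell\neq p$.
\end{cor}
\begin{proof}
Use the extension above with $n=0$, or that of Ex.~\ref{exm:rp2}. The class $y=[B]-p[A]$ vanishes in $K_0(B)$. So it vanishes in both targets, since $p$ is invertible there. On the other hand $\len\Psi(y)=1-p\neq0$. By d\'evissage \cite{Qui73}, $\Psi$ induces a map $K(A)\to K(\FF_p)$, which is $\len\Psi$ on $\pi_0$. The group $K_0(\FF_p)=\ZZ$ injects into $\pi_0L_{K(1)}K(\FF_p)$, because $K(\overline\FF_p)^\wedge_\ell\simeq ku^\wedge_\ell$ \cite{Qui72}. So $y$ is nonzero in both sources.
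\end{proof}

\section{Rees algebras and Hilbert series}\label{sec:rees}

We turn to the positive results. We have to bound the kernel on $K_0$ of a map $R\to R'$, where $R'$ is filtered with bottom stage $R$. Like Quillen \cite[\S6]{Qui73}, we pass to the Rees algebra. D\'evissage is not available for its torsion modules, so we study their Hilbert series instead.

\begin{ntn}
Let $A$ be an $E_\infty$ ring with a strict line $L$, and put $\lambda=[L]$. For an $E_1$ $A$-algebra $R$, let $\Kp(R)$ be the Grothendieck group of those perfect $R$-modules on which $p$ is nilpotent. It is a $K_0(A)$-module, it depends only on $R_{(p)}$, and it commutes with filtered colimits in $R$. Graded objects are graded by \emph{weight}, and $t$ denotes a variable of weight $1$ and degree $0$.
\end{ntn}

\begin{lem}\label{lem:rees}
Let $\tR$ be a nonnegatively graded $E_1$ $A[t]$-algebra such that each $\tR_n$ is a perfect left module over $R=\tR_0$. Put $R'=\colim_t\tR_n$. Let $V$ be a perfect $R$-module whose class dies in $K_0(R')$. Then there are an integer $N\geq1$ and a graded $\tR/t^N$-module $M$ such that:
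\begin{enumerate}
\item each $M_n$ is perfect over $R$, and $[M_n]=[\tR_n\otimes_RV]$ in $K_0(R)$;
\item $M$ is the telescope of an endomorphism of an object of the thick subcategory generated by the weight shifts of $\tR/t$.
\end{enumerate}
The same holds for $\Kp$ in place of $K_0$, and then $p$ is nilpotent on $M$.
\end{lem}
\begin{proof}
Let $\mathcal P$ be the $\infty$-category of compact graded $\tR$-modules, and let $\mathcal P_t$ consist of those on which $t$ is nilpotent. The Verdier quotient $\mathcal P/\mathcal P_t$ is a dense subcategory of $\Perf(R')$, so its $K_0$ injects into $K_0(R')$ \cite{Tho97}. Hence $[\tR\otimes_RV]=[M]$ in $K_0(\mathcal P)$ for some $M\in\mathcal P_t$. This gives (1). Say $t^j$ is null on $M$. Lm.~\ref{lem:telescope} gives (2) with $N=2j$, since $\tR/t^j$ is a finite extension of weight shifts of $\tR/t$.

For $\Kp$, restrict throughout to objects on which $p$ is nilpotent. If $p^a$ is null on $M/t^j$, then $p^{2a}$ is null on the telescope.
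\end{proof}

For the rest of this section and the next, $A$ is $p$-local.

\begin{dfn}
An algebra $P$ in graded $p$-local spectra is \textbf{\emph{connected}} if $P_w=0$ for $w<0$ and $P_0$ is the unit $\one$. It is then uniquely augmented. It has \textbf{\emph{finite type}} if each $P_w$ is a finite $p$-local spectrum. We use the same words for graded $\FF_p$-algebras.

The strict line gives a symmetric monoidal functor $Y\mapsto(Y_w\otimes L^w)_w$ from graded spectra to graded $A$-modules. By summing over $w$ it also gives one to $\Mod_A$. We suppress both from the notation.

Let $P$ be a connected $E_2$ algebra, that is, an algebra in $E_1$ algebras. A \textbf{\emph{$P$-algebra}} is a left $P$-module $R$ in $E_1$ $A$-algebras. Its \textbf{\emph{quotient}} is the $E_1$ $A$-algebra $R\mm P=\one\otimes_PR$. We write $\BAR P=\one\otimes_P\one$.
\end{dfn}

\begin{ntn}\label{ntn:noeth}
Until the end of this section, let $P$ be a connected $E_2$ algebra of finite type, and put $\Gamma=\BAR P$ and $\bG=\FF_p\otimes\Gamma$. We assume given an equivalence of connected $E_1$ $\FF_p$-algebras
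\[\bG\simeq\Gamma^1\otimes\dots\otimes\Gamma^m,\qquad\pi_*\Gamma^i\cong\FF_p[z_i]\ \text{ or }\ \FF_p[z_i]\otimes\Lambda[\eta_i].\]
Here $z_i$ has weight $w_i>0$ and degree $d_i$, and $d_i$ is even if $p$ is odd. We order the factors so that $d_1/w_1\leq\dots\leq d_m/w_m$.

Given $N,j\geq1$, let $Q=P_{<N}$ be the truncation of $P$ to weights less than $N$. Let $E$ be the $E_1$ ring obtained from $\Sph_{(p)}$ by attaching one $E_1$ cell to kill $p^j$. It is connective, its homotopy groups are finite $p$-groups, and $\pi_0E=\ZZ/p^j$. Put
\[\Gamma_Q=\one\otimes_PQ,\qquad\Delta=\Gamma_Q\otimes E.\]
There is an evident algebra map $\Delta\to\bG$.
\end{ntn}

The next argument, which lifts $p$-th powers with the help of a vanishing line, is modelled on the construction of self-maps by Hopkins and Smith \cite{HS}.

\begin{lem}\label{lem:selfmaps}
There are powers $n_1,\dots,n_m>1$ of $p$ and right $\Delta$-modules $U_0=\Delta,U_1,\dots,U_m$ such that $U_i$ is the cofiber of a self-map of $U_{i-1}$ of degree $d_in_i$ and weight $w_in_i$, and
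\[U_i\otimes_\Delta\bG\simeq\bigotimes_{a\leq i}\Gamma^a/z_a^{n_a}\otimes\bigotimes_{a>i}\Gamma^a.\]
Moreover $U_m\otimes_{\Gamma_Q}\Gamma$ is concentrated in finitely many weights.
\end{lem}
\begin{proof}
Assume $U=U_{i-1}$ has been constructed. For a $\Delta$-bimodule $I$ put $\cE(I)=U\otimes_\Delta I\otimes_\Delta U^\vee$, so that $\cE(\Delta)=\End(U)$. The ring $\pi_*\cE(\bG)$ is the tensor product of a finite dimensional algebra with the $\pi_*\Gamma^a$ for $a\geq i$. So $z=z_i$ is central in it. It also vanishes in degree $d$ and weight $w$ unless
\begin{equation}\label{eq:line}
d\geq(d_i/w_i)\,w-c,
\end{equation}
for some constant $c$. We must lift some $z^{p^s}$ to $\cE(\Delta)$, and we do so along
\[\Delta\to\Gamma_Q\otimes\tau_{\leq e}E\to\Gamma_Q\otimes\ZZ/p^j\to\Gamma_Q\otimes\FF_p\to\bG.\]

For each of the last three maps, the source has a finite multiplicative decreasing filtration whose $\mathrm{gr}^0$ is the target. These come respectively from the Whitehead filtration, the $p$-adic filtration, and the weight filtration of $Q$. In the last case $P$ is placed in filtration $0$, so it acts on $\mathrm{gr}\,Q$ through its augmentation, and $\mathrm{gr}\,\Gamma_Q\simeq\Gamma\otimes\mathrm{gr}\,Q$. In all three cases, every graded piece is a finite extension of shifts of $\bG$ as a bimodule over $\mathrm{gr}^0$.

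Applying $\cE$ gives three multiplicative spectral sequences, each with finitely many filtrations. Consider one of them, and let $x$ be an even element of filtration $0$ on the first page which maps to a power of $z$. By the preceding paragraph, both $p$ and $[x,-]$ are nilpotent operators on that page. By the binomial formula, some $x^{p^s}$ is central. By the Leibniz rule, a further $p$-power survives to any given page. So a $p$-power of $x$ lifts. Thus, for every $e$, some $z^{p^s}$ lifts to $\cE(\Gamma_Q\otimes\tau_{\leq e}E)$.

The homotopy of $\cE(\Gamma_Q\otimes\FF_p)$ satisfies \eqref{eq:line} with some constant $c'$. In each weight $\cE(\Gamma_Q\otimes\tau_{>e}E)$ is the limit of the tower induced by the Postnikov tower of $E$, because $U$ is a finite cell module and $\Gamma_Q$ has finite type. So its homotopy satisfies \eqref{eq:line} with constant $c'-e$. For $e>c'+1$, the last obstruction to lifting therefore lies in a zero group. This constructs $U_i$.

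Finally, $U_m\otimes_\Delta\bG$ is finite dimensional. The same Postnikov argument shows that $U_m\otimes_{\Gamma_Q}\Gamma\simeq U_m\otimes_\Delta(\Gamma\otimes E)$ is concentrated in the same weights.
\end{proof}

\begin{prp}\label{prp:noeth}
Let $P$ be as in Nt.~\ref{ntn:noeth}, and put $h(T)=\sum_w\chi(\Gamma_w)T^w$. For any $P$-algebra $R$, each element of the kernel of $\Kp(R)\to\Kp(R\mm P)$ is annihilated by $q(\lambda)$, where $q$ is the polynomial
\[q(T)=h(T)\prod_{i=1}^m(1-T^{w_in_i})\]
for suitable powers $n_i>1$ of $p$.
\end{prp}
\begin{proof}
The sum functor on nonnegatively graded $A$-modules has the lax symmetric monoidal right adjoint $R\mapsto R[t]$. So the graded algebra $P$ acts on the graded $A[t]$-algebra $R[t]$. Put $\tR=\one\otimes_PR[t]$. Then
\[\tR_0\simeq R,\qquad\colim_t\tR_n\simeq R\mm P,\qquad\tR/t\simeq\Gamma\otimes R.\]
Let $c$ lie in the kernel, and take $N$ and $M$ from Lm.~\ref{lem:rees}. The Hilbert series of $M$ is
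\[\sum_n[M_n]\,T^n=\frac{h(\lambda T)}{1-T}\,c.\]

The action of $P$ on $R[t]/t^N$ factors through $Q=P_{<N}$. So the algebra map $R\to R[t]/t^N$ extends to a map $Q\otimes R\to R[t]/t^N$ of $P$-modules in algebras. This gives an algebra map $\Gamma_Q\otimes R\to\tR/t^N$. Choose a nullhomotopy of some $p^j$ on $M$. Then $M$ is a module over $\Delta\otimes R$. With $U=U_m$ as in Lm.~\ref{lem:selfmaps}, the graded $R$-module $U\otimes_\Delta M$ has Hilbert series $q(\lambda T)\,c/(1-T)$, since the degrees $d_in_i$ are even.

We claim that $U\otimes_\Delta M$ vanishes in large weights. Since $E$ has a single $E_1$ cell, there is a cofiber sequence of $\Delta$-modules $E\otimes\Sigma M\to E\otimes M\to M$. So it suffices to treat $U\otimes_{\Gamma_Q}M$. By Lm.~\ref{lem:rees}(2) we may replace $M$ by $\tR/t=\Gamma\otimes R$, and then the claim is the last assertion of Lm.~\ref{lem:selfmaps}.

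The coefficient of $T^n$ in $q(\lambda T)\,c/(1-T)$ is $q(\lambda)c$ for large $n$. Hence $q(\lambda)c=0$.
\end{proof}

As a first application, we climb the tower of Thom spectra used in the proof of the nilpotence theorem \cite{DHS}.

\begin{cor}\label{cor:MU}
The kernel of $\Kp(A)\to\Kp(A\otimes MU)$ is $p$-power torsion.
\end{cor}
\begin{proof}
Let $X(n)$ be the Thom spectrum of $\Omega SU(n)\to\Omega SU\simeq BU$, so that $X(1)=\Sph$ and $\colim X(n)=MU$. Loop the fibration $S^{2n+1}\to BSU(n)\to BSU(n+1)$ twice and take Thom spectra. This exhibits the $E_1$ ring $X(n+1)$ as the quotient of $X(n)$ by $\Sigma^\infty_+\Omega^2S^{2n+1}$; compare \cite{Bea}. The latter underlies the free $E_2$ algebra $P$ on a class of degree $2n-1$ and weight $1$. Here $\pi_*\bG=\FF_p[z]$ with $z$ even. Apply Pr.~\ref{prp:noeth} to $R=A\otimes X(n)$ and the trivial strict line. Then $q(T)=(1-T^{n_1})/(1-T)$, and $q(\lambda)=n_1$ is a power of $p$. Now pass to the colimit.
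\end{proof}

\section{Quotients by free algebras}\label{sec:free}

The homology of a free $E_\infty$ algebra is far from noetherian. We shall nevertheless build such an algebra from pieces to which Pr.~\ref{prp:noeth} applies. The decomposition is an algebraic counterpart of the fibrations of James and Toda for iterated loop spaces of spheres.

\begin{dfn}
A connected $E_2$ algebra $P$ is \textbf{\emph{harmless}} if, for all $A$ and $L$ and every $P$-algebra $R$, each element of the kernel of $\Kp(R)\to\Kp(R\mm P)$ is annihilated by $(1-\lambda^{p^s})^a$ for some $s$ and $a$.
\end{dfn}

\begin{lem}\label{lem:closure}
Filtered colimits of harmless algebras are harmless. If $P'\to P$ is a map of connected $E_3$ algebras, and if $P'$ and $P''=\one\otimes_{P'}P$ are harmless, then so is $P$.
\end{lem}
\begin{proof}
The first claim holds because $\Kp$ commutes with filtered colimits. For the second, $P$ is an algebra in the monoidal $\infty$-category of $P'$-modules in $E_1$ algebras, and $\one\otimes_{P'}-$ is monoidal. So $R\mm P'$ is a $P''$-algebra, and $(R\mm P')\mm P''\simeq R\mm P$.
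\end{proof}

\begin{rec}\label{rec:bar}
The iterated bar construction $\BAR^r$ is a symmetric monoidal functor from connected $E_{r+s}$ algebras to connected $E_s$ algebras. It commutes with base change, and it takes the free algebra on $Y$ to the free algebra on $\Sigma^rY$. Its augmentation ideal is the $r$-fold suspension of the $E_r$ indecomposables \cite{BM}, \cite[\S13]{GKRW}. By induction on weight, it detects equivalences.

A connected $E_r$ algebra $P$ is the colimit of its \emph{skeleta} $\sk_mP$. One obtains $\sk_mP$ from $\sk_{m-1}P$ by coning off, as an $E_r$ algebra, the fiber of $(\sk_{m-1}P)_m\to P_m$. The map $\sk_mP\to P$ is characterized by two properties: it is an equivalence in weights $\leq m$, and $\BAR^r\sk_mP$ is concentrated in weights $\leq m$. Indeed, an algebra with the second property is built from cells of weight $\leq m$, so maps out of it see only those weights of the target. It follows that skeleta commute with base change to $\FF_p$ and with bar constructions. Skeleta and bar constructions preserve finite type.
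\end{rec}

\begin{rec}
Let $F_r(y)$ be the free $E_r$ $\FF_p$-algebra on a class $y$ of degree $|y|$ and positive weight. We need the following from Cohen's calculations \cite{Coh}. If $p=2$ or $|y|+r$ is even, then $\pi_*F_{r+1}(y)$ contains classes $\xi^iy$ for $i\geq0$, whose weight is $p^i$ times that of $y$. Up to units, the homology suspension $\sigma$ commutes with $\xi$ and with the Bockstein $\beta$, and $\sigma^r\xi^iy=(\sigma^ry)^{p^i}$. If $p$ and $|\eta|$ are odd, then
\begin{equation}\label{eq:cohen}
\pi_*F_2(\eta)=\Lambda[\xi^i\eta\mid i\geq0]\otimes\FF_p[\beta\xi^i\eta\mid i\geq1].
\end{equation}
These facts are stated for generators of positive degree. The general case follows by shifting degrees by an even multiple of the weight, which is a symmetric monoidal operation on graded complexes.
\end{rec}

\begin{dfn}
Let $r\geq1$, and let the weight $w$ of $y$ be a power of $p$. If $p=2$ or $|y|+r$ is even, let $\hF_r(y)$ be the skeleton $\sk_{(p-1)w}$ of $F_{r+1}(y)$, regarded as an $E_r$ algebra. An \textbf{\emph{$r$-atom}} is an $E_r$ $\FF_p$-algebra which is either some $\hF_r(y)$, or some $F_r(y)$ with $p$ and $|y|+r$ odd.
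\end{dfn}

For $p=2$ we have $\hF_r(y)=F_r(y)$.

\begin{lem}\label{lem:atoms}
Let $r\geq1$.
\begin{enumerate}
\item Every $(r+1)$-atom is equivalent, as an $E_r$ algebra, to a tensor product $C_0\otimes C_1\otimes\cdots$ of $r$-atoms in which each $C_0\otimes\dots\otimes C_i$ is a skeleton.
\item If $p$ and $|\eta|$ are odd, then $\pi_*\hF_1(\eta)=\Lambda[\eta]\otimes\FF_p[\beta\xi\eta]$.
\end{enumerate}
\end{lem}
\begin{proof}
First consider $F_{r+1}(y)$, where $p=2$ or $|y|+r$ is even. The classes $\xi^iy$ give $E_r$ maps $\hF_r(\xi^iy)\to F_{r+1}(y)$. Since the target is $E_{r+1}$, we can multiply them to get an $E_r$ map
\begin{equation}\label{eq:james}
\bigotimes_{i\geq0}\hF_r(\xi^iy)\longrightarrow F_{r+1}(y).
\end{equation}
Put $u=\sigma^ry$. On $\pi_*\BAR^r$, this is the multiplication map
\[\bigotimes_{i\geq0}\FF_p\{1,u^{p^i},\dots,u^{(p-1)p^i}\}\longrightarrow\FF_p[u],\]
which is bijective. So \eqref{eq:james} is an equivalence. The first $i$ factors contribute the powers of $u$ below $u^{p^i}$, so their product is a skeleton by Rc.~\ref{rec:bar}.

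Now let $p$ be odd. By \eqref{eq:james}, $\pi_*\hF_r(y)$ is a subring of $\pi_*F_{r+1}(y)$, and in weight $pw$ its cokernel is spanned by $\xi y$. For degree reasons it therefore contains $\beta\xi y$. In particular $\pi_*\hF_1(\eta)$ contains $\Lambda[\eta]\otimes\FF_p[\beta\xi\eta]$. Also \eqref{eq:james} gives $F_2(\eta)\simeq\hF_1(\eta)\otimes F_2(\xi\eta)$. Comparing dimensions by means of \eqref{eq:cohen} proves (2).

It remains to treat the atom $\hF_{r+1}(y)$ for $p$ odd. We have just seen that it contains $y'=\beta\xi y$. We obtain an $E_r$ map
\[F_r(y)\otimes F_{r+1}(y')\longrightarrow\hF_{r+1}(y).\]
Put $\eta=\sigma^ry$. On $\pi_*\BAR^r$, this is the multiplication map $\FF_p\{1,\eta\}\otimes\FF_p[\beta\xi\eta]\to\pi_*\hF_1(\eta)$, which is bijective by (2). So the map is an equivalence. Here $|y|+r$ is odd and $|y'|+r$ is even. Hence $F_r(y)$ is an $r$-atom, and \eqref{eq:james} decomposes $F_{r+1}(y')$. The product of $F_r(y)$ with the first $i$ factors of $F_{r+1}(y')$ has $\BAR^r$ in weights at most $w+(p^i-1)pw$. The next factor begins in the larger weight $p^{i+1}w$. So these partial products are skeleta.
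\end{proof}

These splittings need not lift to the sphere. The skeleta do lift, and that suffices.

\begin{prp}\label{prp:atoms}
Let $r\geq2$, and let $P$ be a connected $E_r$ algebra of finite type. If $\FF_p\otimes P$ is equivalent as an $E_r$ algebra to an $(r+1)$-atom, then $P$ is harmless.
\end{prp}
\begin{proof}
By Lm.~\ref{lem:atoms}, $P$ is the colimit of a sequence of skeleta $P^i$ whose base change to $\FF_p$ is the sequence of products $C_0\otimes\dots\otimes C_i$ of $r$-atoms. It suffices to show that each $P^i$ is harmless. We use induction on $r$.

Let $r=2$. The bar construction of a $2$-atom on a class of weight $w$ has homotopy $\FF_p[z]$ with $z$ of weight $w$, or $\Lambda[\eta]\otimes\FF_p[z]$ with $\eta$ odd of weight $w$ and $z$ of weight $pw$. In both cases $z$ is even if $p$ is odd. So Pr.~\ref{prp:noeth} applies to $P^i$. The polynomial $q$ is a product of factors of the form
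\[\frac{1-T^{wn}}{1-(-1)^{|z|}T^w}\qquad\text{or}\qquad(1-T^w)\,\frac{1-T^{pwn}}{1-T^{pw}},\]
where $w$ and $n>1$ are powers of $p$. So $q$ divides a power of some $1-T^{p^s}$.

Let $r\geq3$, and put $P^{-1}=\one$. The quotient $\one\otimes_{P^{i-1}}P^i$ is a connected $E_{r-1}$ algebra of finite type whose base change to $\FF_p$ is the $r$-atom $C_i$. It is harmless by induction. By Lm.~\ref{lem:closure} and induction on $i$, so is $P^i$.
\end{proof}

\begin{cor}\label{cor:free}
The free $E_\infty$ algebra on a class of weight $1$ and any degree $d$ is harmless.
\end{cor}
\begin{proof}
It is the colimit of the free $E_{r+1}$ algebras on that class, taken over those $r\geq2$ for which $d+r$ is even. Each of these satisfies the hypotheses of Pr.~\ref{prp:atoms}.
\end{proof}

\section{Cell attachments in characteristic zero}\label{sec:rational}

\begin{ntn}
For a map of $A$-modules $x\colon\Sigma^dL\to A$, let $A\mm x$ be the $E_\infty$ ring $A\otimes_{\Sym_A(\Sigma^dL)}A$, where the two maps to $A$ are induced by $0$ and $x$.
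\end{ntn}

Over $\QQ$ the free algebras are small, but we can no longer lift elements by raising them to powers. We replace that argument by Prouhet's classical construction of two lists of integers with the same low power sums.

\begin{prp}\label{prp:rational}
If $A$ is a $\QQ$-algebra, then each element $c$ of the kernel of $K_0(A)\to K_0(A\mm x)$ is annihilated by a power of $1-\lambda$.
\end{prp}
\begin{proof}
If $d$ is even, then the $A$-module $A\mm x$ is the cofiber of $x$. Restriction of scalars gives $(1-\lambda)c=0$.

Let $d$ be odd. Since $\Sigma^2\QQ$ is a strict line, we may replace $L$ by $\Sigma^{d+1}L$ and assume $d=-1$. Let $\mathcal V$ be the abelian category of graded $\QQ$-vector spaces with a locally nilpotent operator $y$ of weight $-1$. We let $y$ act on tensor products by the Leibniz rule. The functor from graded complexes to $D(\mathcal V)$ that sets $y=0$ has right adjoint $V\mapsto\mathrm{fib}(y)$. This right adjoint is conservative, preserves colimits, and satisfies the projection formula. It takes the unit to the free $E_\infty$ $\QQ$-algebra $P$ on a class of degree $-1$ and weight $1$. So $D(\mathcal V)$ is the symmetric monoidal $\infty$-category of graded $P$-modules. Base change along $x$ gives a symmetric monoidal exact functor
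\[\gamma\colon D(\mathcal V)\to\Mod_A\]
which turns the weight shift into $L\otimes_A-$. If $z$ has weight $1$ and $yz=1$, then $\QQ[z]$ corresponds to the augmentation of $P$. So $\gamma(\QQ[z])=A\mm x$.

Regard $\QQ[z,t]$ as an algebra in $\mathcal V$, with $yz=t$ and with $t$ now of weight $0$. Give $\tR=\gamma(\QQ[z,t])$ the grading by polynomial degree. Lm.~\ref{lem:rees}, applied to this grading, produces a graded $\tR/t^N$-module $M$ with
\[[M_n]=(1+\lambda+\dots+\lambda^n)\,c\qquad(n\geq0).\]

Let $\cL^n\in\mathcal V$ be the part of $\QQ[z^{\pm1},t]/t^N$ of polynomial degree $n$. Then $\cL^0=\QQ[u]/u^N$, where $u=t/z$ has weight $-1$, and $\cL^n$ is free over $\cL^0$ on $z^n$. We have $y(u)=-u^2$ and $y(z^n)=nuz^n$. Let $M'$ be the base change of $M$ to $\bigoplus_n\gamma(\cL^n)$. The map $M_n\to M'_n$ is an equivalence for large $n$, by Lm.~\ref{lem:rees}(2) and the same fact for $\tR/t$. Since $\cL^n\otimes_{\cL^0}\cL^{n'}\cong\cL^{n+n'}$, the functor
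\[\mu(V)=\gamma(V)\otimes_{\gamma(\cL^0)}M'_0\]
on $\cL^0$-modules in $\mathcal V$ satisfies $\mu(\cL^n)\simeq M'_n$. It takes short exact sequences to cofiber sequences.

Let $\cU=\QQ\langle u,y\rangle/(yu-uy+u^2)$, with both generators in weight $-1$, and let $\cU_N=\cU/(u^N)$. Any finite dimensional graded $\cU_N$-module is an $\cL^0$-module in $\mathcal V$. For example, $\cU_N/\cU_N(y-nu)$ is $\cL^n$ with weights lowered by $n$. So for large $n$ its image under $\mu$ has class $(1+\lambda^{-1}+\dots+\lambda^{-n})c$.

In $\cU[u^{-1}]$ put $\vartheta=u^{-1}y$, so that $\vartheta u=u(\vartheta-1)$. For a list $a=(a_0,\dots,a_{m-1})$ of integers, consider the element
\[\Pi_a=u^m\prod_i(\vartheta-a_i)=\bigl(y-(a_{m-1}-(m-1))u\bigr)\cdots\bigl(y-(a_1-1)u\bigr)\bigl(y-a_0u\bigr)\]
of $\cU$, and put $V_a=\cU_N/\cU_N\Pi_a$. The factors of $\Pi_a$ are monic in $y$, so they are not zero divisors in $\cU_N$. Hence $V_a$ has a filtration whose $i$-th quotient is $\cU_N/\cU_N(y-(a_i-i)u)$ with weights lowered by $i$. If all the $a_i$ are large, then $\mu(V_a)$ is perfect, and
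\begin{equation}\label{eq:class}
(\lambda-1)\,[\mu(V_a)]=\sum_i(\lambda^{1-i}-\lambda^{-a_i})\,c.
\end{equation}

For large $n$, choose lists $a$ and $a'$ of length $m=2^{N-1}$ such that
\[\sum_iT^{a_i}-\sum_iT^{a'_i}=T^n(1-T)^N.\]
Their power sums of exponent less than $N$ agree. Hence $\prod(\vartheta-a_i)-\prod(\vartheta-a'_i)$ has degree at most $m-N$ in $\vartheta$. Since $u^k\vartheta^k\in\cU$ for all $k$, we get $\Pi_a-\Pi_{a'}\in u^N\cU$. Thus $V_a=V_{a'}$, and \eqref{eq:class} gives $\lambda^{-n}(1-\lambda^{-1})^Nc=0$.
\end{proof}

\section{An induction theorem for Galois extensions}\label{sec:induction}

We now assemble the primes. For any $E_\infty$ ring $A$ there is an exact sequence of $K_0(A)$-modules
\begin{equation}\label{eq:fracture}
\bigoplus_p\Kp(A)\to K_0(A)\to K_0(A\otimes\QQ).
\end{equation}
It comes from the Verdier quotient of $\Perf(A)$ by its torsion objects, as in Lm.~\ref{lem:rees}.

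\begin{proof}[Proof of Th.~\ref{thm:C}]
By the small object argument, there is a transfinite composite $A\to A^\infty$ of maps of the form $A'\to A'\mm x$ such that every map $\Sigma^dL\otimes_AA^\infty\to A^\infty$ of $A^\infty$-modules is null. Then the invertible module $L^{-1}\otimes_AA^\infty$ has no homotopy, so $A^\infty=0$.

After $p$-localization, $A'\mm x$ is the quotient of $A'$ by the algebra of Cor.~\ref{cor:free}. By transfinite induction, every element of $\Kp(A)$ is annihilated by some $(1-\lambda^{p^s})^a$. In the same way, Pr.~\ref{prp:rational} shows that every element of $K_0(A\otimes\QQ)$ is annihilated by a power of $1-\lambda$. If $p$ is invertible in $\pi_0A$, then $\Kp(A)=0$. So by \eqref{eq:fracture}, $1\in K_0(A)$ is annihilated by a power of $1-\lambda^n$, where $n$ is a product of primes that are not invertible in $\pi_0A$.
\end{proof}

\begin{cor}\label{cor:prime}
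Let $A\to B$ be a faithful $C_\ell$-Galois extension, where the prime $\ell$ is invertible in $\pi_0A$. Then $[B]=\ell$ in $K_0(A)_\QQ$.
\end{cor}
\begin{proof}
Let $S$ be the \'etale extension of $\Sph[1/\ell]$ with $\pi_0S=\ZZ[1/\ell,\zeta_\ell]$ \cite[\S7.5]{HA}. As $A\otimes S$ is free of rank $\ell-1$ over $A$, base change is rationally injective on $K_0$. So we may assume that $A$ is an $S$-algebra.

The inclusion $\mu_\ell\subset(\pi_0S)^\times$ lifts to a map of spectra $\mu_\ell\to\mathrm{gl}_1S$, because $\ell$ acts invertibly on the higher homotopy groups of $\mathrm{gl}_1S$. A faithful character of $C_\ell$ thus gives maps of spectra
\[\ZZ\to(\Sigma\mu_\ell)^{BC_\ell}\to(\Sigma\,\mathrm{gl}_1S)^{BC_\ell}.\]
These define a strict line in $\Fun(BC_\ell,\Perf(S))$, whose first $\ell$ powers sum to the regular representation. Its image is a strict line $L$ over $A$ with $\lambda^\ell=1$ and $[B]=1+\lambda+\dots+\lambda^{\ell-1}$.

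By Th.~\ref{thm:C}, $\lambda^n-1$ is nilpotent for some $n$ prime to $\ell$. So $\lambda-1$ is nilpotent. Hence the idempotent $1-[B]/\ell$ is nilpotent, and therefore zero.
\end{proof}

\begin{thm}\label{thm:upper}
Let $H\neq1$ be an essential subgroup for a faithful $G$-Galois extension $A\to B$. Then $H$ is an abelian $p$-group, for a prime $p$ that is not invertible in $\pi_0A$.
\end{thm}
\begin{proof}
By Lm.~\ref{lem:essential} we may assume $H=G$. By \eqref{eq:fracture}, an idempotent of $K_0(A)_\QQ$ is zero as soon as it vanishes in $K_0(A\otimes\QQ)_\QQ$ and annihilates every $\Kp(A)_\QQ$. We use this twice.

Assume that $G$ is not abelian. By Th.~\ref{thm:swan}, $e_G$ vanishes in $K_0(A\otimes\QQ)_\QQ$ and in $K_0(A\otimes MU)_\QQ$. By Cor.~\ref{cor:MU}, it annihilates every $\Kp(A)_\QQ$. So $e_G=0$, a contradiction. Thus $G$ is abelian.

Next, $e_G$ is nonzero in $K_0(A_{(p)})_\QQ$ for some prime $p$, since otherwise the same criterion would make it zero. Let $\ell$ be a prime dividing $|G|$, and choose a subgroup $G'$ of index $\ell$. We have $[G/G']\,e_G=0$ in $\Omega(G)_\QQ$. If $\ell$ were invertible in $\pi_0A_{(p)}$, then Cor.~\ref{cor:prime} would give $[G/G']=\ell$ in $K_0(A_{(p)})_\QQ$, and $e_G$ would vanish there. So $\ell=p$, and $p$ is not invertible in $\pi_0A$.
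\end{proof}

\begin{proof}[Proof of Th.~\ref{thm:A}]
The conditions are necessary by Ths.~\ref{thm:upper} and~\ref{thm:swan}. The trivial subgroup is essential for $\ZZ\to\prod_G\ZZ$. If $H\neq1$ is an abelian $p$-group, take the $H$-Galois extension $A\to B$ of Th.~\ref{thm:examples}, with $A$ a $\ZZ$-algebra if $H$ is cyclic. Coinducing $B$ from $H$ to $G$ gives a faithful $G$-Galois extension of $A$. Its homomorphism $\Omega(G)\to K_0(A)$ is restriction to $H$ followed by an injection, and $e_H^G$ restricts to $e_H^H\neq0$.
\end{proof}

\begin{proof}[Proof of Th.~\ref{thm:B}]
By Lm.~\ref{lem:essential} and Th.~\ref{thm:cmnn}, it suffices to show that no subgroup $H\neq1$ is essential. By Th.~\ref{thm:upper}, the only case to consider is that in which $A$ is an $\FF_p$-algebra and $H$ is a $p$-group. Then $\FF_p[H]$ is an iterated extension of trivial representations, so $[B]=|H|$ in $K_0(B^{hH})$. Thus $e_1^H=1$ there, and $H$ is not essential.
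\end{proof}

\section{An epilogue on the chromatic descent theorems}\label{sec:epilogue}

There are strong descent theorems for $K$-theory that make no hypothesis on the transfer, and we explain how they fit with ours. Clausen, Mathew, Naumann and Noel \cite{CMNN2} proved that $L_{T(n+1)}K$ satisfies descent along $T(n)$-local Galois extensions whose group is a $p$-group, where $p$ is the prime implicit in $T(n)$. Ben-Moshe, Carmeli, Schlank and Yanovski \cite{BCSY} extended this to higher $p$-groups. Burklund and Clausen have announced the case of arbitrary finite groups; see \cite[Rk.~3.30]{Jin}.

These theorems concern a single positive height, at the prime at which the rings are localized. The rings of \S\ref{sec:examples} are $p$-power torsion, and the failure in Cor.~\ref{cor:K1} is seen rationally and at the \emph{other} primes. So there is no conflict. Th.~\ref{thm:B} treats all heights and all primes at once, height zero included, and its proof uses none of these theorems. Cochain extensions with coefficients in $\FF_p$ were used by Mathew \cite{MatTHH} to show that $THH$ need not satisfy Galois base change. By Th.~\ref{thm:B}, no extension of $\FF_p$-algebras can violate descent for periodically localized $K$-theory, so the higher powers of $p$ in our examples are needed.

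We do not know whether a nontrivial subgroup can be essential for a faithful Galois extension of $L_n$-local rings with $n\geq1$. By Th.~\ref{thm:upper}, any such subgroup is an abelian $p$-group.

\end{document}
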